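\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks]{hyperref}
\usepackage{geometry}

\newcommand{\vol}{{\rm vol}}
\newcommand{\hvol}{\widehat{\rm vol}}
\newcommand{\ord}{{\rm ord}}
\newcommand{\Spec}{{\rm Spec}\,}
\newcommand{\Ram}{{\rm Ram}}
\newcommand{\Nm}{{\rm Nm}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
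\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exmp}[thm]{Example}

\begin{document}

\title{Valuations of Small Log Discrepancy: A Sharp Margulis Lemma}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that, on an $n$-dimensional klt singularity with arbitrary boundary, all divisors of log discrepancy less than $1/2n$ are toric valuations of a single toric germ which extracts no other divisor. The constant $1/2n$ is optimal for every $n\ge2$. These divisors are therefore the primitive lattice points of a convex set. In the same way, the integral log canonical places of any complement are the lattice points of one convex cone. As an application, we prove a sharp Blaschke--Santal\'o inequality between the normalized volume and the volume of the dual complex.
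\end{abstract}

\tableofcontents

\section{Introduction}

All varieties are defined over $\bC$. In \cite{LX18}, Li and Xu studied the minimizer of the normalized volume \cite{Li18} with two tools: birational models on which several divisors of small log discrepancy meet like toric divisors, and convex geometry on the Reeb cone. That program is now complete. Every klt singularity has a canonical K-semistable degeneration \cite{Blu18, LX18, Xu20, LWX21, XZ21, XZ25}, and these degenerations are bounded once the dimension and the coefficients are fixed and the volume is bounded below \cite{XZ24}.

Much less is known when the volume collapses. The simplest cause of collapse is a divisor of small log discrepancy, since $\hvol\le n^{n-1}\cdot{\rm mld}$ \cite{Han26}. In Riemannian geometry, the theory of collapse starts from the Margulis lemma: loops shorter than a dimensional constant generate an almost nilpotent group (see \cite{CFG92}). In this paper we prove a counterpart for klt singularities, with divisors in place of loops and log discrepancy in place of length, and we determine the best constant.

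\subsection{The strategy of studying small divisors}

A birational model that extracts many divisors is toroidal at best near each stratum separately, and a simplex of its dual complex has at most $n$ vertices. We want one chart that sees all the divisors, however many there are.

We find it on the degeneration $\cX\to\bA^s$ defined by $s$ divisors simultaneously. The main point is that the central fiber is reduced of dimension $n$. If it were not, a discriminant or a coordinate function would vanish along a stratum, and log canonicity would force a short vector into its Newton polyhedron. There are $s$ variables, but the torus action confines the exponents to a space of dimension at most $n$. By Carath\'eodory's theorem, only $n$ of the divisors then matter. The chart is the quotient by the torus of a neighborhood of a general point of the central fiber.

\subsection{Geometry of small divisors}

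Let $x$ be a closed point of a normal variety $X$ of dimension $n$. For a lattice $N$ of rank $k$ and a strongly convex rational polyhedral cone $\sigma\subset N_\bR$ of dimension $k$, we write $o\in U_\sigma$ for the affine toric variety and its fixed point.

\begin{defn}\label{d-chart}
Let $E_1,\dots,E_s$ be distinct prime divisors over $X$ whose centers contain $x$. A \emph{toric chart} for them consists of a birational morphism $\pi\colon X'\to X$ from a normal variety (not necessarily proper), a closed point $x'\in X'$, and an \'etale morphism
$$(X',x')\to \big(U_\sigma\times\bA^{n-k},(o,0)\big)$$
with the following properties. Here $v_\xi$ is the toric valuation at $x'$ defined by $\xi\in\sigma$.
\begin{enumerate}
\item[(a)] The cone $\sigma$ is spanned by vectors $\xi_1,\dots,\xi_s\in N$ with $v_{\xi_i}=\ord_{E_i}$, and the center on $X$ of every $v_\xi$ contains $x$.
\item[(b)] Every $\pi$-exceptional prime divisor is one of the $E_i$.
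\end{enumerate}
\end{defn}

\begin{thm}\label{t-main}
Let $(X,B)$ be an $n$-dimensional lc pair with $X$ of klt type. Let $E_1,\dots,E_s$ be distinct prime divisors over $X$ whose centers contain $x$. Assume that
\begin{equation}\label{e-thin}
\sum_{i\in J}A_{X,B}(E_i)<\frac12\qquad\text{whenever } |J|\le n.
\end{equation}
Then $E_1,\dots,E_s$ have a toric chart. If all nonzero coefficients of $B$ are at least $\frac12$, the chart can be chosen so that the crepant pull back of $B$ is supported on the toric boundary.
\end{thm}

There is no restriction on $s$, and the first assertion puts no condition on the coefficients of $B$. Applying it to all small divisors at once gives the Margulis lemma.

\begin{thm}\label{t-margulis}
Let $x\in(X,D)$ be an $n$-dimensional klt singularity. The prime divisors $E$ over $X$ whose centers contain $x$ and which satisfy $A_{X,D}(E)<\frac1{2n}$, if there are any, have a common toric chart. They correspond bijectively to the primitive lattice points of the convex set
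$$\Big\{\xi\in\sigma\ \Big|\ A_{X,D}(v_\xi)<\frac1{2n}\Big\}.$$
\end{thm}

The constants are optimal. For every $n\ge2$ and $\frac1{2n}<c<1$ there is a klt singularity with $n$ divisors of log discrepancy $c$ that have no toric chart, and for $c=\frac1{2n}$ there is such an lc pair (Example \ref{ex-sharp}).

Condition \eqref{e-thin} holds trivially for log canonical places. Let $x\in(X,D)$ be klt, and let $B\ge D$ be such that $(X,B)$ is lc but not klt at $x$. We call $B$ a \emph{complement}, and shrink $X$ so that all lc centers contain $x$. On a log resolution, consider the strata of the union of the divisors with $A_{X,B}=0$. Let $k$ be their maximal codimension, and put
\begin{equation}\label{e-V}
\cV(X,D,B)=\sum_{Z}\ \prod_{E\supset Z}\frac1{A_{X,D}(E)},
\end{equation}
where $Z$ runs over the strata of codimension $k$ and $E$ over the $k$ divisors through $Z$. This is a weighted volume of the dual complex.

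\begin{thm}\label{t-cone}
There are a lattice $N$ of rank $k$, a convex cone $C\subset N_\bR$, and an injective map $\xi\mapsto v_\xi$ from $C$ to the lc places of $(X,B)$, such that:
\begin{enumerate}
\item it restricts to a bijection from $C\cap N$ onto the set of all integral divisorial valuations with $A_{X,B}=0$;
\item $A_{X,D}(v_\xi)$ is linear in $\xi$, and $v_\xi(f)$ is concave for every nonzero $f\in\cO_{X,x}$;
\item the set $\{\xi\in C\mid A_{X,D}(v_\xi)\le1\}$ is bounded, of volume $\cV(X,D,B)/k!$.
\end{enumerate}
\end{thm}

Thus the integral lc places can be given the structure of a saturated submonoid of $\bZ^k$, although $X$ may have no torus action. The cone is not canonical and need not be closed; one can think of it as the dual complex cut open. There is also a global version.

\begin{cor}\label{c-global}
Let $(V,\Delta)$ be a projective lc pair of dimension $d$, with $K_V+\Delta\sim_\bQ0$ and $V$ of Fano type. There are a lattice $N'$ of rank at most $d$, a convex cone $C'\subset N'_\bR$, and an injection of $C'$ into the valuations of $\bC(V)$ along which $A_{V,\Delta}$ is convex. It identifies the lattice points of $\{A_{V,\Delta}<\frac1{2d+2}\}\subset C'$ with all the integral divisorial valuations of log discrepancy less than $\frac1{2d+2}$.
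\end{cor}

We compare these statements with earlier work. By the ACC for log canonical thresholds \cite{HMX14}, divisors of sufficiently small log discrepancy can be made lc places of one pair; this is how the weak lc models of \cite{LX18} are built. A dlt model then gives a separate chart for each simplex \cite{dFKX17}. That argument gives no common chart, and its constant is necessarily doubly exponentially small in $n$, by the examples in \cite[8.16]{Kol97}. The characterizations of toric pairs in \cite{BMSZ18, MS21} require the boundary to have many components compared with the dimension and the rank of the class group, whereas Theorem \ref{t-main} has no such hypothesis. Toroidal methods of a different kind are used in \cite{Bir23}.

The degeneration that we use is not new. For two valuations it appears in \cite{LWX21, ABHLX20, ABB23}, and for Koll\'ar models in \cite{XZ25}. For lc places, its flatness is closely related to the valuatively independent bases of \cite{BL26}. What is added here is the sharp criterion for reducedness (Proposition \ref{p-key}) and the passage from the degeneration to a single convex chart.

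\subsection{Applications to normalized volumes}

For a klt singularity with $\bQ$-boundary, write $\theta(X,D,x)=\hvol(X,D,x)/n^n$. At a point of a Gromov--Hausdorff limit of K\"ahler--Einstein Fano manifolds, this is the metric volume density \cite{LX18}. Let $\omega_k$ be the volume of the unit ball in $\bR^k$.

\begin{thm}\label{t-volume}
Let $x\in(X,D)$ be an $n$-dimensional klt singularity, with $D$ a $\bQ$-divisor.
\begin{enumerate}
\item For every complement $B$, with $k$ as in \eqref{e-V},
$$\theta(X,D,x)\cdot\cV(X,D,B)\le\frac{\big((k-1)!\,\omega_{k-1}\big)^2}{k^k}.$$
The constant is optimal for all $1\le k\le n$.
\item For $0<\epsilon<\frac1{2n}$, the number of prime divisors over $X$ with center containing $x$ and log discrepancy at most $\epsilon$ is at most $n+5\epsilon^2/\theta(X,D,x)$.
\end{enumerate}
\end{thm}

For toric singularities, the link between normalized volumes and the Blaschke--Santal\'o inequality is due to Moraga and S\"uss \cite{MSu21}. Part (1) says that no klt singularity exceeds the toric bound.

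\begin{rem}
Our motivation was Shokurov's ACC conjecture for minimal log discrepancies, which after \cite{Lan26} would imply the termination of flips. We do not prove it. A divisor computing the minimal log discrepancy need not be small, nor an lc place of any complement, and then Theorem \ref{t-main} need not apply to it.
\end{rem}

\subsection{Outline of the paper}

Part \ref{p-1} contains the structure theory. Section \ref{s-pre} records the basic properties of toric charts and a lemma on Newton polyhedra. Section \ref{s-deg} proves Theorems \ref{t-main} and \ref{t-margulis}, and Section \ref{s-cone} passes to infinitely many divisors. Part \ref{p-2} applies the charts to normalized volumes. The appendix shows that the constants are optimal.

\part{Geometry of small divisors}\label{p-1}

\section{Preliminaries}\label{s-pre}

{\bf Notation and conventions}: Our terminology is that of \cite{KM98, Kol13}. In a pair $(X,B)$, the $\bR$-divisor $B$ is effective and $K_X+B$ is $\bR$-Cartier. We say that $X$ is of klt type if $(X,\Delta_0)$ is klt for some $\Delta_0$. We write $A_{X,B}$ for the log discrepancy of divisors and of quasi-monomial valuations, and $K=\bC(X)$. An \emph{integral divisorial valuation} is one of the form $q\cdot\ord_E$ with $q\in\bN=\bZ_{\ge0}$. The dual lattice of $N$ is $M$, and $|\cdot|$ denotes the volume on $N_\bR$ or $M_\bR$ for which the lattice has covolume one.

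\subsection{Toric charts}

Fix a toric chart. Let $z^m\in K$, for $m\in M$, be the pull backs of the characters, and let $y=(y_1,\dots,y_{n-k})$ be the coordinates of $\bA^{n-k}$. Every $f\in\cO_{X',x'}$ has an expansion $f=\sum_{m\in\sigma^\vee\cap M}f_m(y)z^m$ with $f_m\in\bC[[y]]$, and
\begin{equation}\label{e-toricval}
v_\xi(f)=\min\{\la\xi,m\ra\mid f_m\neq0\}.
\end{equation}

\begin{lem}\label{l-chart}
\begin{enumerate}
\item The map $\xi\mapsto v_\xi$ is injective on $\sigma$. The valuation $v_\xi$ is $\bZ$-valued if and only if $\xi\in N$. It is then integral divisorial, and it equals some $\ord_E$ exactly when $\xi$ is primitive.
\item For every nonzero regular function $f$ on $X$, the function $\xi\mapsto v_\xi(f)$ is concave and piecewise linear.
\item For every pair $(X,\Delta)$, the function $\xi\mapsto A_{X,\Delta}(v_\xi)$ is convex and piecewise linear.
\end{enumerate}
\end{lem}

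\begin{proof}
Parts (1) and (2) follow from \eqref{e-toricval} and $v_\xi(z^m)=\la\xi,m\ra$. For (3), let $\Sigma\subset X'$ be the preimage of the toric boundary of $U_\sigma$. Then $K_{X'}+\Sigma\sim0$ and $A_{X',\Sigma}(v_\xi)=0$. Write $K_{X'}+\Delta'=\pi^*(K_X+\Delta)$. By Definition \ref{d-chart}, all exceptional divisors lie in $\Sigma$, so $\Delta'$ is effective outside $\Sigma$. For $m$ deep inside $\sigma^\vee$, the $\bR$-Cartier divisor $F=\Delta'-\Sigma+{\rm div}(z^m)$ is therefore effective. Every quasi-monomial valuation $v$ with a center on $X'$ satisfies
\begin{equation}\label{e-A}
A_{X,\Delta}(v)=A_{X',\Sigma}(v)+v(z^m)-v(F).
\end{equation}
Near $x'$, the divisor $F$ is a nonnegative combination of divisors of regular functions. So $v_\xi(F)$ is concave and piecewise linear by \eqref{e-toricval}.
\end{proof}

\subsection{Newton polyhedra of small dimension}

Call a vector \emph{positive} if all its coordinates are positive.

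\begin{lem}\label{l-newton}
Let $I$ be a finite set, and let $L\subset\bR^I$ be a linear subspace of dimension at most $n$ containing a positive vector. Let $\Lambda\subset\bN^I\setminus\{0\}$ be a nonempty subset of a translate of $L$. Suppose that $b\in\bR^I$ satisfies
$$\min_{m\in\Lambda}\la\lambda,m\ra\le\la\lambda,b\ra\qquad\text{for all }\lambda\in\bQ^I_{>0}.$$
Then $\sum_{i\in J}b_i\ge1$ for some $J\subset I$ with $|J|\le n$.
\end{lem}

\begin{proof}
By Dickson's lemma we may assume that $\Lambda$ is finite. By the separation theorem, $b\ge q$ coordinatewise for some $q\in{\rm conv}(\Lambda)$. Subtract from $q$ the largest multiple of the positive vector of $L$ that keeps it in ${\rm conv}(\Lambda)$. Then $q$ lies on a face of dimension at most $n-1$. By Carath\'eodory's theorem, it is a convex combination of at most $n$ points of $\Lambda$. For each of these points choose an index at which its coordinate is at least $1$, and let $J$ be the set of chosen indices. Then $\sum_{i\in J}b_i\ge\sum_{i\in J}q_i\ge1$.
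\end{proof}

\section{Degenerations and charts}\label{s-deg}

In this section we work under the assumptions of Theorem \ref{t-main}. We may assume that $X=\Spec R$ is affine. Put $c_i=A_{X,B}(E_i)$, so that $0\le c_i<\frac12$.

\subsection{The simultaneous degeneration}

For $m\in\bZ^s$, let $\fa_m=\{f\in R\mid\ord_{E_i}(f)\ge m_i\text{ for all }i\}$. Set
$$\cR=\bigoplus_{m\in\bZ^s}\fa_m\,t^{-m}\subset R[t_1^{\pm1},\dots,t_s^{\pm1}],\qquad\cX=\Spec\cR.$$
We give $\fa_mt^{-m}$ degree $m$. This defines an action of $T=(\bC^*)^s$ with $\cX/\!/T=X$. Let $H_i=\{t_i=0\}$, and let $H_I=\bigcap_{i\in I}H_i$ be the scheme-theoretic intersection. The central fiber is $\cX_0=H_{\{1,\dots,s\}}$. The complement of $\bigcup H_i$ is $X\times T$, and we let $\cB$ be the closure of $B\times T$.

\begin{lem}\label{l-rees}
\begin{enumerate}
\item $\cX$ is a normal Cohen--Macaulay variety. Each $H_i$ is a prime Cartier divisor, and $\ord_{H_i}|_K=\ord_{E_i}$.
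\item The pair $(\cX,\Gamma)$ is lc, where $\Gamma=\cB+\sum_i(1-c_i)H_i$.
\item The image of $\cX_0$ in $X$ contains $x$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose $\Delta_0$ with $(X,\Delta_0)$ klt. For small $\epsilon>0$, the boundary $\Delta=(1-\epsilon)B+\epsilon\Delta_0$ is klt and $A_{X,\Delta}(E_i)<1$ for all $i$. By \cite[Corollary 1.4.3]{BCHM10}, there is a projective birational morphism $Y\to X$, with $Y$ $\bQ$-factorial, that extracts exactly the exceptional $E_i$. The variety $Y$ is of Fano type over $X$, so the ring
$$\bigoplus_{m\in\bN^s}H^0\Big(Y,-\sum m_iE_i\Big)=\bigoplus_{m\in\bN^s}\fa_m$$
is finitely generated \cite[Corollaries 1.1.9 and 1.3.2]{BCHM10}. Together with the $t_i$ it generates $\cR$.

Define the valuation $\nu_i(\sum f_mt^{-m})=\min_m(\ord_{E_i}(f_m)-m_i)$. Then $\cR$ consists of the elements of $R[t^{\pm1}]$ on which all $\nu_i$ are nonnegative, so it is normal. Since $\nu_j(t_i)=\delta_{ij}$, the ideal $t_i\cR$ is the center of $\nu_i$. Thus $H_i$ is prime and $\ord_{H_i}=\nu_i$.

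Consider the birational morphism $\rho\colon\cX\to X\times\bA^s$. The valuation $\nu_i$ is given by blowing up $E_i\times\{t_i=0\}\subset Y\times\bA^s$. Hence
$$K_\cX+\Gamma=\rho^*\Big(K_{X\times\bA^s}+B\times\bA^s+\sum_i\{t_i=0\}\Big),$$
which proves (2). Similarly, for small $\delta>0$ the klt boundary $\Delta\times\bA^s+(1-\delta)\sum\{t_i=0\}$ has an effective crepant pull back. So $\cX$ is of klt type, hence Cohen--Macaulay.

Finally, the degree zero part of $\cR/(t_1,\dots,t_s)$ is the quotient of $R$ by the sum of the ideals of the centers of the $E_i$. So $\cX_0$ maps onto the intersection of these centers.
\end{proof}

\subsection{Reducedness of the central fiber}

\begin{prop}\label{p-key}
Let $I\subset\{1,\dots,s\}$.
\begin{enumerate}
\item $H_I$ is reduced of pure codimension $|I|$.
\item No irreducible component of $H_I$ is contained in a component of $\Gamma$ of coefficient at least $\frac12$, other than the $H_i$ with $i\in I$.
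\end{enumerate}
In particular, $(\cX,\sum H_i)$ is simple normal crossing at every generic point of $\cX_0$.
\end{prop}

\begin{proof}
We argue by induction on $|I|$, the case $I=\emptyset$ being trivial. Every $H_l$ has coefficient greater than $\frac12$ in $\Gamma$. So the inductive hypothesis shows that $H_I$ has pure codimension $|I|$. It is then Cohen--Macaulay, and for (1) it suffices to prove generic reducedness.

Fix an irreducible component $Z$ of $H_I$, with its reduced structure. It is $T$-invariant. Let $M_Z\subset\bZ^s$ be the group generated by the degrees of the homogeneous elements of $\cR$ that do not vanish on $Z$. Let $G\subset T$ be the largest subtorus acting trivially on $Z$. A character $m\in\bZ^s$ is trivial on $G$ exactly when $m\in(M_Z)_\bR$. Put
$$L=(M_Z)_\bR\cap\bR^I.$$

Choose a smooth closed point $p\in Z$ lying on no other component of $H_I$. Since $\cR^G\to\cO(Z)$ is surjective, there are $G$-invariant functions $y=(y_1,\dots,y_{\dim Z})$ in $\cR$ that restrict to regular parameters of $Z$ at $p$. The morphism $g=(t_I,y)\colon\cX\to\bA^{n+s}$ is quasi-finite at $p$. It induces a finite $G$-equivariant extension of normal domains
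$$S_0=\bC[[t_I,y]]\ \subset\ S=\widehat\cO_{\cX,p}.$$
As $S$ is Cohen--Macaulay, it is free over $S_0$, say of rank $d$. We will show that $d=1$.

By the \emph{exponents} of an element of $S_0$ we mean the $m\in\bN^I$ such that $t^m$ has a nonzero coefficient in $\bC[[y]]$. The exponents of a $G$-invariant element lie in $L$, and those of a semi-invariant element lie in a translate of $L$. For $\lambda\in\bR^I_{>0}$, let $\mu_\lambda$ be the valuation of $S_0$ given by the minimum of $\la\lambda,m\ra$ over the exponents. Every extension of $\mu_\lambda$ to $S$ is centered on $\cX$ at the generic point of $Z$.

\medskip
\noindent{\bf Step 1:} \emph{$\dim L\le n$, and $L$ contains a positive vector.}

Choose $\lambda$ with $\bQ$-linearly independent coordinates, and an extension $\mu'$ of $\mu_\lambda$ to $S$. For $m\in M_Z\cap\bZ^I$ there is $f\in K^*$ such that $ft^{-m}$ is a unit at the generic point of $Z$. Then $\mu'(f)=\la\lambda,m\ra$. So $\dim L$ is at most the rational rank of $\mu'|_K$, which is at most $n$.

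Next take $0\ne f\in R$ with $\ord_{E_i}(f)>0$ for all $i$. It is $G$-invariant and divisible by $t_1\cdots t_s$ in $\cR$. Its norm $\Nm(f)\in S_0$ is nonzero, $G$-invariant and divisible by each $t_i$ with $i\in I$. Any of its exponents is a positive vector of $L$.

\medskip
\noindent{\bf Step 2:} \emph{$S$ has a basis $1=b_1,b_2,\dots,b_d$ over $S_0$ in which $b_2,\dots,b_d$ are $G$-invariant and vanish on $Z$.}

The ideal of $Z$ in $\cR$ is homogeneous, and it maps onto the maximal ideal of $S/(t_I,y)$. So there is a basis $1,b_2,\dots,b_d$ whose members other than $1$ are homogeneous elements of this ideal. Let $b$ be one of them, and put
$$Q=\{m\in\bR^I\mid m+\deg b\in(M_Z)_\bR\}.$$
This set is empty or a translate of $L$. We must show that $0\in Q$.

Fix $i\in I$, and let $I'=I\setminus\{i\}$. By induction and excellence, $S/(t_{I'})$ is reduced. It is free over $\bC[[t_i,y]]$ and $b$ belongs to a basis, so $b$ is not nilpotent there. By the Cayley--Hamilton theorem, for some $j\ge1$ the $j$-th coefficient of the characteristic polynomial of $b$ is nonzero modulo $(t_{I'})$. This coefficient has the same $G$-weight as $b^j$. Dividing a suitable exponent by $j$, we get $a_ie_i\in Q$ for some $a_i\ge0$, where $e_i$ is the $i$-th basis vector.

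If some $a_i=0$, we are done. Otherwise $L$ contains all the differences $a_ie_i-a_le_l$, which span the hyperplane $\sum m_i/a_i=0$. It also contains a positive vector, so $L=\bR^I$. Again $0\in Q$.

\medskip
\noindent{\bf Step 3:} \emph{$d=1$.}

Let $\delta=\det({\rm Tr}(b_\alpha b_\beta))\in S_0$ be the discriminant, and put $\Lambda=(L\cap\bN^I)\setminus\{0\}$. For $(\alpha,\beta)\ne(1,1)$, the element $b_\alpha b_\beta$ is $G$-invariant and nilpotent modulo $(t_I)$. So all exponents of its trace lie in $\Lambda$. Each term of the determinant has at least $d-1$ such factors. Hence
\begin{equation}\label{e-lower}
\mu_\lambda(\delta)\ge(d-1)\min_{m\in\Lambda}\la\lambda,m\ra.
\end{equation}

Let $\Ram$ be the ramification divisor of $g$ near $p$. Then
$$K_\cX+\Gamma=g^*\Big(K_{\bA^{n+s}}+\sum_{i\in I}(1-c_i)\{t_i=0\}\Big)+\Theta,\qquad
\Theta=\Ram+\cB+\sum_{l\notin I}(1-c_l)H_l.$$
In particular $\Theta$ is $\bR$-Cartier, and $\Theta\ge\Ram$. Let $\lambda\in\bQ_{>0}^I$, let $\mu'$ be an extension of $\mu_\lambda$ to $S$, and write $c=(c_i)_{i\in I}$. The restriction of $\mu'$ to $\bC(\cX)$ is divisorial. By the Hurwitz formula for log discrepancies \cite[proof of Proposition 5.20]{KM98} and Lemma \ref{l-rees}(2),
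\begin{equation}\label{e-lc}
0\le A_{\cX,\Gamma}(\mu')=\la\lambda,c\ra-\mu'(\Theta).
\end{equation}

From now on let $g$ denote the finite map $\Spec S\to\Spec S_0$. For $0\neq h\in S$ we have $g_*{\rm div}(h)={\rm div}(\Nm\,h)$ and $\mu_\lambda(\Nm\,h)=\sum_{\mu'}d_{\mu'}\,\mu'(h)$, where the local degrees $d_{\mu'}$ add up to $d$. By linearity, $\mu_\lambda(g_*\Theta)=\sum d_{\mu'}\,\mu'(\Theta)$. Since $g_*\Ram={\rm div}(\delta)$, we obtain
\begin{equation}\label{e-upper}
\mu_\lambda(\delta)\le\mu_\lambda(g_*\Theta)\le d\,\la\lambda,c\ra.
\end{equation}

If $d\ge2$, then \eqref{e-lower} and \eqref{e-upper} give $\min_\Lambda\la\lambda,m\ra\le\la\lambda,2c\ra$ for all $\lambda\in\bQ_{>0}^I$. By Step 1 and Lemma \ref{l-newton}, there is $J$ with $|J|\le n$ and $\sum_Jc_i\ge\frac12$. This contradicts \eqref{e-thin}. So $S=S_0$, which proves (1).

\medskip
\noindent{\bf Step 4:} \emph{Proof of (2).}

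Suppose that $Z$ lies in a component $F$ of $\Gamma$ as in (2). The ideal of $F$ is homogeneous and $\cX$ is smooth at $p$. So $F$ has a homogeneous local equation $h$ at $p$, and $h\in(t_I)S_0$. The exponents of $h$ are nonzero and lie in a translate of $L$. Since $\Theta\ge\frac12F$, inequality \eqref{e-lc} gives $\mu_\lambda(h)\le\la\lambda,2c\ra$. Lemma \ref{l-newton} again contradicts \eqref{e-thin}.
\end{proof}

\subsection{Construction of the chart}\label{ss-chart}

For an irreducible component $Z$ of $\cX_0$ and $\lambda\in\bR^s_{\ge0}$, consider the monomial valuation at the generic point of $Z$ that gives $t_i$ weight $\lambda_i$. We write $w^Z_\lambda$ for its restriction to $K$.

\begin{proof}[Proof of Theorem \ref{t-main}]
By Lemma \ref{l-rees}(3), there is a component $Z$ of $\cX_0$ whose image contains $x$. Put $M=M_Z$, and let $N$ be its dual and $k$ its rank. Let $\xi_i\in N$ be the restriction to $M$ of the $i$-th coordinate, and let $\sigma$ be the cone spanned by the $\xi_i$. It has dimension $k$. By Step 1 above, $k\le n$ and $\sigma$ is strongly convex. Note that $\sigma^\vee\cap M=M\cap\bN^s$.

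Choose a homogeneous $h\in\cR$, not vanishing on $Z$, such that $\cR_h$ has homogeneous units $u_1,\dots,u_k$ whose degrees form a basis of $M$. For $m\in M$, let $u^m$ be the monomial of degree $m$ in the $u_j$. Put
$$\cU=\Spec\cR_h,\qquad R'=(\cR_h)^T=\cR_h\cap K,\qquad X'=\Spec R'.$$
Since $R\subset R'\subset K$, the normal variety $X'$ maps birationally to $X$.

Let $T_Z\subset T$ be the kernel of the action on $Z$. The $u_j$ define an equivariant morphism $\cU\to T/T_Z$. If $W$ is its fiber over the identity, then
$$\cU=T\times^{T_Z}W,\qquad X'=W/\!/T_Z,\qquad Z\cap\cU\cong(T/T_Z)\times(Z\cap W).$$
Take a general point $p\in Z\cap W$, with image $x'\in X'$. Choose $y_1,\dots,y_{n-k}\in R'$ restricting to regular parameters of $Z\cap W$ at $p$. By Proposition \ref{p-key}, the functions $t_i$, $u_j-1$, $y_l$ form a regular system of parameters of $\cX$ at $p$. So the $T_Z$-equivariant morphism $(t,y)\colon W\to\bA^s\times\bA^{n-k}$ is \'etale at the fixed point $p$. By Luna's fundamental lemma \cite{Lun73}, the induced morphism
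$$X'\to(\bA^s/\!/T_Z)\times\bA^{n-k}=U_\sigma\times\bA^{n-k}$$
is \'etale at $x'$. The characters pull back to $z^m=u^mt^m$. Comparing expansions at $p$ and at $x'$, we find
\begin{equation}\label{e-w}
w^Z_\lambda=v_{\lambda_1\xi_1+\dots+\lambda_s\xi_s}\qquad\text{for }\lambda\in\bR^s_{\ge0}.
\end{equation}
In particular $v_{\xi_i}=\ord_{E_i}$, and the center of each $v_\xi$ contains the image of $Z$. This is condition (a) of Definition \ref{d-chart}.

Since $R'=\cR_h\cap K$, the valuation of any prime divisor of $X'$ is, up to a multiple, the restriction of the valuation of a prime divisor of $\cU$. Such a divisor of $\cU$ does not dominate $X$. So it is either some $H_i$, or the closure of $F\times T$ for a prime divisor $F\subset X$. This gives (b).

Finally, assume that the coefficients of $B$ are at least $\frac12$. By Proposition \ref{p-key}(2) and the generality of $p$, the orbit $Tp$ is disjoint from the support of $\cB$. Both are closed and invariant in $\cU$, so their images in $X'$ are disjoint. Hence the only components of $B$ that can pass through $x'$ are among the $E_i$. Shrinking $X'$ around $x'$ completes the proof.
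\end{proof}

\begin{proof}[Proof of Theorem \ref{t-margulis}]
A klt pair has only finitely many divisors of log discrepancy less than $1$. Those in the statement satisfy \eqref{e-thin}, so they have a toric chart. By Lemma \ref{l-chart}, the displayed set is convex, and the $\xi_i$ are distinct primitive lattice points of it. Conversely, each primitive lattice point of it defines a divisor of log discrepancy less than $\frac1{2n}$ whose center contains $x$. By injectivity, it is one of the $\xi_i$.
\end{proof}

\section{The convex cone of lc places}\label{s-cone}

\subsection{Compatible charts}

\begin{prop}\label{p-limit}
Let $(X,B)$ be lc, with $X$ affine and of klt type. Let $\cE$ be a nonempty set of prime divisors over $X$ whose centers contain $x$, and assume that \eqref{e-thin} holds for every finite subset. Then there are a lattice $N$ of rank at most $n$, vectors $\xi_E\in N$ for $E\in\cE$ spanning a convex cone $C$ of full dimension, and a map $\xi\mapsto v_\xi$ on $C$, with the following property. For every sufficiently large finite $\cF\subset\cE$, the cone spanned by $\{\xi_E\}_{E\in\cF}$, with the lattice $N$ and the valuations $v_\xi$, is that of a toric chart for $\cF$.
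\end{prop}

\begin{proof}
For a finite $\cF\subset\cE$, let $\cX_\cF$ be the degeneration of Section \ref{s-deg}. Let $\Pi_\cF$ be the set of components of its central fiber whose image in $X$ contains $x$. It is finite and nonempty.

Let $\cF\subset\cF'$ and $Z'\in\Pi_{\cF'}$. By Proposition \ref{p-key}, a unique component of $H_\cF\subset\cX_{\cF'}$ contains $Z'$, and it is not contained in $H_E$ for any $E\in\cF'\setminus\cF$. The complement of these divisors is $\cX_\cF\times(\bC^*)^{\cF'\setminus\cF}$. There our component has the form $Z\times(\bC^*)^{\cF'\setminus\cF}$. The image of $Z$ under the good quotient $\cX_\cF\to X$ is closed, so it contains the image of $Z'$. Thus $Z\in\Pi_\cF$, and by construction
\begin{equation}\label{e-compat}
w^{Z'}_{(\lambda,0)}=w^Z_\lambda.
\end{equation}
The maps $Z'\mapsto Z$ form an inverse system of nonempty finite sets. Fix an element $(Z_\cF)$ of its limit, and let $N_\cF$ and $\sigma_\cF$ be the lattice and the cone constructed from $Z_\cF$ in Section \ref{ss-chart}.

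A linear relation among the $\xi_E$ can be written as $\sum\lambda_E\xi_E=\sum\lambda'_E\xi_E$ with $\lambda,\lambda'\ge0$. By \eqref{e-w} and Lemma \ref{l-chart}(1), it is equivalent to $w_\lambda=w_{\lambda'}$. So by \eqref{e-compat}, the assignment $\xi_E\mapsto\xi_E$ defines an injective linear map $\iota\colon(N_\cF)_\bR\to(N_{\cF'})_\bR$ compatible with the valuations.

A point of $\sigma_\cF$ is a lattice point exactly when its valuation is $\bZ$-valued. Moreover, any vector can be moved into $\sigma_\cF$ by adding an integral combination of the $\xi_E$. Hence $N_\cF=\iota^{-1}(N_{\cF'})$. The ranks are at most $n$, so the lattices stabilize to a lattice $N$. We take $C=\bigcup\sigma_\cF$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-cone}]
Apply Proposition \ref{p-limit} to the set of all divisors with $A_{X,B}(E)=0$. By Lemma \ref{l-chart}, $A_{X,B}(v_\xi)$ is convex and homogeneous on $C$. It is nonnegative and vanishes on the generators, so it vanishes identically. Part (1) and injectivity now follow from Lemma \ref{l-chart}(1).

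The concavity of $v_\xi(f)$ follows from Lemma \ref{l-chart}(2), since units of $\cO_{X,x}$ have value zero. The function $A_{X,D}(v_\xi)=v_\xi(B-D)$ is concave because $B-D$ is effective and $\bR$-Cartier. It is also convex, hence linear.

Let $P=\{\xi\in C\mid A_{X,D}(v_\xi)\le1\}$. On a log resolution, the integral lc places are the monomial valuations with integer weights along the strata used in \eqref{e-V}. So by (1),
\begin{equation}\label{e-count}
\#(qP\cap N)=\frac{\cV(X,D,B)}{k!}\,q^k+O(q^{k-1}).
\end{equation}
The convex set $P$ has nonempty interior. If it were unbounded, it would contain the sum of a ball and a ray, and a large multiple of $P$ would contain infinitely many lattice points. So $P$ is bounded, and $\#(qP\cap N)\sim|P|\,q^{{\rm rank}\,N}$. Comparing with \eqref{e-count} gives ${\rm rank}\,N=k$ and part (3).
\end{proof}

\subsection{Log Calabi--Yau pairs}

\begin{proof}[Proof of Corollary \ref{c-global}]
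Choose a klt log Fano pair $(V,\Delta_0)$ with $\bQ$-coefficients. Let $x\in X$ be the affine cone over $V$ with respect to a Cartier multiple of $-(K_V+\Delta_0)$, and let $B$ be the cone over $\Delta$. Then $X$ is of klt type and $(X,B)$ is lc \cite[Section 3.1]{Kol13}. Computing on the blow up of the vertex, we see that every $\bC^*$-invariant quasi-monomial valuation $v$ with a center on $X$ satisfies
$$A_{X,B}(v)=A_{V,\Delta}(v|_{\bC(V)}).$$

Let $\cE$ consist of the exceptional divisor $V$ over the vertex, together with the cones over all divisors $E$ with $A_{V,\Delta}(E)<\frac1{2d+2}$. Apply Proposition \ref{p-limit} with $n=d+1$. Let $e\in N$ be the primitive vector corresponding to $V$. Put $N'=N/\bZ e$, and let $C'$ be the image of $C$.

Fix a large finite $\cF\subset\cE$ containing $V$, and put $Z=Z_\cF$. The $\bC^*$-action of the cone lifts to $\cX_\cF$, fixes the $t_i$ and preserves $Z$. So the $v_\xi$ are $\bC^*$-invariant. Suppose that $f\in R$ has degree $j$ and that $ft^{-m}\in\cR$ does not vanish on $Z$. Then $v_\xi(f)=\la\xi,m\ra$ on $\sigma_\cF$, and in particular $j=\la e,m\ra$. Such $m$ generate $M$. This has two consequences.

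First, for every $m\in M\cap e^\perp$ there is $f\in\bC(V)$ with $v_\xi(f)=\la\xi,m\ra$ on $\sigma_\cF$. Second, every nonzero bihomogeneous element of $\bC(Z)$ has bidegree of the form $(\la e,m\ra,m)$. Now let $f\in\bC(V)^*$, and let $m$ be the slope of $\xi\mapsto v_\xi(f)$ at a very general point. Then $ft^{-m}$ has a nonzero residue in $\bC(Z)$ of bidegree $(0,m)$, so $m\in e^\perp$.

It follows that $v_\xi|_{\bC(V)}$ depends only on the image of $\xi$ in $N'_\bR$, determines this image, and is $\bZ$-valued exactly when the image lies in $N'$. The convex function $A_{X,B}(v_\xi)$ descends to $C'$. Every point of $C'\cap N'$ lifts to $C\cap N$, so it gives an integral divisorial valuation. By the choice of $\cE$, every integral divisorial valuation of log discrepancy less than $\frac1{2d+2}$ arises in this way.
\end{proof}

\part{Normalized volumes}\label{p-2}

\section{Comparison with toric volumes}

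In this section $x\in(X,D)$ is klt and $D$ is a $\bQ$-divisor. Recall that $\hvol(X,D,x)$ is the infimum of $A_{X,D}(v)^n\vol(v)$ over the valuations centered at $x$. We use the following known results.
\begin{itemize}
\item The function $x\mapsto\hvol(X,D,x)$ is lower semicontinuous on closed points \cite{BL21}.
\item (Blaschke--Santal\'o; see \cite{MP90}.) A convex body $P\subset\bR^k$ with barycenter $0$ satisfies $|P|\,|P^\circ|\le\omega_k^2$.
\item (Blichfeldt \cite{Bli21}.) A convex body $P\subset\bR^k$ whose lattice points affinely span $\bR^k$ contains at most $k!\,|P|+k$ lattice points.
\end{itemize}

\subsection{The volume of a chart}

For $\xi$ in the interior of $\sigma$, put $\vol_\sigma(\xi)=k!\,|\{m\in\sigma^\vee\mid\la\xi,m\ra\le1\}|$.

\begin{prop}\label{p-vol}
For every toric chart of rank $k$ and every $\xi$ in the interior of $\sigma$,
$$\theta(X,D,x)\le k^{-k}A_{X,D}(v_\xi)^k\,\vol_\sigma(\xi).$$
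\end{prop}

\begin{proof}
Put $a=A_{X,D}(v_\xi)$. Let $v$ be the monomial valuation centered at $x'$ with $v(z^m)=\la\xi,m\ra$ and $v(y_l)=a/k$. Then $v\ge v_\xi$ on $\cO_{X',x'}$, and $A_{X',\Sigma}(v)=(n-k)a/k$. By \eqref{e-A}, we get $A_{X,D}(v)\le na/k$.

The valuation ideals of $v$ on $X$ are the contractions of those on $X'$, so their colengths are no larger. Hence
$$\vol_X(v)\le\vol_{X'}(v)=\vol_\sigma(\xi)\,(a/k)^{k-n}.$$
This proves the inequality with $\pi(x')$ in place of $x$. The same argument applies when $x'$ is replaced by a general point of the center of $v_\xi$ on $X'$. The images of these points are dense in the center of $v_\xi$ on $X$, which contains $x$. We conclude by lower semicontinuity.
\end{proof}

\subsection{The Santal\'o inequality and the number of small divisors}

\begin{proof}[Proof of Theorem \ref{t-volume}]
Write $\theta=\theta(X,D,x)$ and $A(\xi)=A_{X,D}(v_\xi)$.

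(1) Let $\sigma\subset C$ be one of the $k$-dimensional cones exhausting the cone of Theorem \ref{t-cone}. The function $A$ is linear. Let $\xi$ be the barycenter of $P_0=\sigma\cap\{A=1\}$. Choose volume-preserving linear coordinates in which $A$ is the first coordinate and $\xi=(1,0,\dots,0)$, and view $P_0$ in $\bR^{k-1}$. Then
$$k!\,|\sigma\cap\{A\le1\}|=(k-1)!\,|P_0|,\qquad\vol_\sigma(\xi)=(k-1)!\,|P_0^\circ|.$$
By Proposition \ref{p-vol} and the Blaschke--Santal\'o inequality,
$$\theta\cdot k!\,|\sigma\cap\{A\le1\}|\le k^{-k}\big((k-1)!\,\omega_{k-1}\big)^2.$$
As $\sigma$ increases to $C$, the left hand side tends to $\theta\cdot\cV(X,D,B)$ by Theorem \ref{t-cone}(3). Optimality is shown in Example \ref{ex-toric}.

(2) Suppose there are $s\ge2$ such divisors. They have a toric chart by Theorem \ref{t-main}. Its rank satisfies $2\le k\le n$, so $\epsilon<\frac14$. The set $P=\sigma\cap\{A\le1\}$ is a convex body. Let $\xi$ be its barycenter. By Jensen's inequality, $A(\xi)\le k/(k+1)$. Also
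$$\{m\in\sigma^\vee\mid\la\xi,m\ra\le1\}\subset(\xi-P)^\circ.$$
Proposition \ref{p-vol} and the Blaschke--Santal\'o inequality give
$$\theta\cdot k!\,|P|\le\beta_k:=\frac{(k!\,\omega_k)^2}{(k+1)^k}.$$
The body $\epsilon P$ contains $0,\xi_1,\dots,\xi_s$. So Blichfeldt's inequality gives $s+1\le k+\beta_k\epsilon^k/\theta$. Finally,
$$\beta_2=\frac{4\pi^2}9<5,\qquad\beta_3=\pi^2,\qquad
\frac{\beta_{k+2}}{\beta_k}=4\pi^2\Big(\frac{k+1}{k+3}\Big)^{k+2}\le\frac{4\pi^2}{e^2}<6.$$
Since $\epsilon<\frac14$, it follows that $\beta_k\epsilon^k\le5\epsilon^2$ for all $k\ge2$.
\end{proof}

\appendix
\section{Examples: optimality of the constants}

\begin{exmp}\label{ex-sharp}
Let $n\ge2$ and $X=\bA^n$, with coordinates $y_1,\dots,y_{n-1},z$. Put
$$\ell_i=y_i\ \ (i<n),\qquad\ell_n=y_1+\dots+y_{n-1}-z^2.$$
Let $E_i=\{\ell_i=0\}$ and $D=(1-c)\sum E_i$, where $0<c<1$. The map $(\ell_1,\dots,\ell_n)$ is a double cover of $\bA^n$ branched along a hyperplane $H$, and $(X,D)$ is the crepant pull back of
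$$\Big(\bA^n,\ (1-c)\sum_i\{t_i=0\}+\tfrac12H\Big).$$
Any $n$ of these $n+1$ hyperplanes are independent, so blowing up the origin is a log resolution. The exceptional divisor has log discrepancy $nc-\frac12$. Thus $(X,D)$ is lc for $c=\frac1{2n}$ and klt for $c>\frac1{2n}$, and $A_{X,D}(E_i)=c$.

Suppose that $E_1,\dots,E_n$ had a toric chart. Then $\pi$ would have no exceptional divisor, so it would be an open immersion because $X$ is smooth. The $E_i$ would be toric boundary divisors through the smooth point $x'$, and would cross normally there. But their only common point is the origin, where the $d\ell_i$ are linearly dependent. So there is no chart.
\end{exmp}

\begin{exmp}\label{ex-toric}
Let $\sigma$ be the cone over $\{1\}\times P_0$, where $P_0\subset\bR^{k-1}$ is a lattice polytope. Let $X=U_\sigma\times\bA^{n-k}$, $x=(o,0)$ and $D=0$, and let $B$ be the pull back of the toric boundary of $U_\sigma$. Then $\cV(X,D,B)=(k-1)!\,|P_0|$. The normalized volume of a toric singularity is computed by toric valuations \cite{Blu18}, so
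$$\theta(X,D,x)\cdot\cV(X,D,B)=\frac{((k-1)!)^2}{k^k}\,|P_0|\,\min_{q\in{\rm int}P_0}|(P_0-q)^\circ|.$$
When rescalings of $P_0$ converge to a ball, this tends to the constant of Theorem \ref{t-volume}(1).

For Theorem \ref{t-volume}(2), take $X=\{uv=z^r\}\times\bA^{n-2}$ and $D=(1-\epsilon)\,{\rm div}(z)$. There are $r+1$ divisors of log discrepancy $\epsilon$, and $\theta=\epsilon^2/r$ at the origin. So the term $\epsilon^2/\theta$ has the correct order.
\end{exmp}

\end{document}
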